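\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cond}{{\bf (C0)}}
\newcommand{\X}{{\bf X}}
\newcommand{\A}{{\bf A}}
\newcommand{\B}{{\bf B}}
\newcommand{\HH}{{\bf H}}
\newcommand{\I}{{\bf I}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\T}{{\bf T}}
\newcommand{\U}{{\bf U}}
\newcommand{\V}{{\bf V}}
\newcommand{\W}{{\bf W}}
\newcommand{\En}{\mathcal E}
\newcommand{\Rem}{\mathcal R}
\newcommand{\ind}{\mathbb I}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Pb}{\mathbb P}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

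\title[Sharp CLT for Products of Random Matrices]{A Sharp Central Limit Theorem for Singular Values of the Product of Any Number of Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s_1,\dots,s_n$ be the singular values of a normalized product of $m$ independent $n\times n$ matrices with independent real entries having four moments. For every $m\ge1$ and every absolutely continuous $f$ we prove that $\sum_kf(s_k^2)$ satisfies the central limit theorem without normalization if and only if $f$ belongs to $H^{1/2}$ on the support of the Fuss--Catalan law. The limiting mean and variance are explicit. Otherwise the limit is Gaussian after division by a truncated $H^{1/2}$ norm. For entries $\pm1$ we show that continuity together with $f\in H^{1/2}$ is not sufficient.
\end{abstract}

\maketitle

Smooth linear statistics of a large random matrix usually have Gaussian fluctuations of order one. G\"otze, Naumov and Tikhomirov~\cite{GNT} established this for the singular values of a product of two matrices with independent entries and test functions with five derivatives. They left the case of more factors open.

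A second question, unsettled already for one factor, is how rough the test function may be. Johansson~\cite{Jo} conjectured that finiteness of the limiting variance is the only condition needed. We treat any number of factors, and prove that in this model Johansson's criterion is correct for absolutely continuous functions and false for continuous ones. Four moments suffice, and no restriction is imposed at the edges of the spectrum.

\tableofcontents

\section{Introduction}

Fix $m\ge1$. Let $X^{(q)}_{jk}$, $1\le j,k\le n$, $1\le q\le m$, be real random variables whose laws may depend on all indices and on $n$. We say that the conditions \Cond{} hold if\\
a) these variables are independent;\\
b) $\E X^{(q)}_{jk}=0$ and $\E(X^{(q)}_{jk})^2=1$;\\
c) $\E(X^{(q)}_{jk})^4=\mu_4$ for a constant $\mu_4<\infty$.\\
Put $\kappa_4=\mu_4-3$. To identify the limit we also use Lindeberg's condition
\begin{equation}\label{eq:Lind}
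\frac1{n^2}\sum_{q,j,k}\E(X^{(q)}_{jk})^4\,\ind\{|X^{(q)}_{jk}|>t\sqrt n\}\to0\quad\text{for all }t>0.
\end{equation}
It is automatic when all entries have one fixed law, and it is also needed in the truncation step of~\cite{GNT}.

Let $\X^{(q)}=n^{-1/2}[X^{(q)}_{jk}]$, and let $s_1,\dots,s_n$ be the singular values of $\W=\X^{(1)}\cdots\X^{(m)}$. The empirical distribution function $F_n$ of $s_1^2,\dots,s_n^2$ converges to the Fuss--Catalan law $G_m$, see~\cite{AGT}. Its support is $[0,K]$ with $K=K_m=(m+1)^{m+1}/m^m$. We describe it by the function
\begin{equation}\label{eq:w}
w_m(z)=\int\frac{t\,dG_m(t)}{z-t},\qquad zw_m(z)=(1+w_m(z))^{m+1}.
\end{equation}
For $0<x<K$ we write $w(x)=w_m(x+i0)$; see~\eqref{eq:param} for an elementary formula. Our object is
$$
S(f)=\sum_{k=1}^nf(s_k^2),\qquad S^0(f)=S(f)-n\int f\,dG_m .
$$

\subsection{Main result}
Let $\Pi=\{(u,v):0<u<v<K\}$, and let $\Pi_n$ be the part of $\Pi$ where $G_m(v)-G_m(u)\ge1/n$. For real $f$ define
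$$
\En_n(f)=\iint_{\Pi_n}\frac{(f(v)-f(u))^2}{(v-u)^2}\,du\,dv,\qquad
\Lambda_n(x,y)=\iint_{\Pi_n}\frac{\ind\{x,y\in[u,v)\}}{(v-u)^2}\,du\,dv .
$$
Define $\En(f)$ and $\Lambda(x,y)$ in the same way with $\Pi$ in place of $\Pi_n$. Then $\En_n(f)\uparrow\En(f)$, and $\En(f)<\infty$ means $f\in H^{1/2}(0,K)$. Put
$$
\Gamma(x,y)=\log\left|\frac{w(x)-\overline{w(y)}}{w(x)-w(y)}\right|.
$$

\begin{theorem}\label{th:main}
Let $m\ge1$ and assume \Cond{} and~\eqref{eq:Lind}. Let $f:[0,\infty)\to\R$ be a Borel function which is absolutely continuous on $[0,K+\varepsilon]$ for some $\varepsilon>0$.

{\rm(i)} If $\En(f)<\infty$, then $S^0(f)$ converges in distribution to a Gaussian variable with variance and mean
\begin{align}
\sigma^2(f)&=\frac1{\pi^2}\int_0^K\!\!\int_0^K\Gamma(x,y)f'(x)f'(y)\,dx\,dy+m\kappa_4\Big[\int xf'(x)\,dG_m(x)\Big]^2,\label{eq:var}\\
\mathfrak m(f)&=\frac1{2\pi}\int_0^Kf'(x)\imag\big[m\log(1+w)+\log(1-mw)-m\kappa_4w^2\big]\,dx,\label{eq:mean}
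\end{align}
where $w=w(x)$. If $f$ is bounded, all moments converge as well; in particular $S(f)-\E S(f)$ converges to $\mathcal N(0,\sigma^2(f))$.

{\rm(ii)} If $\En(f)=\infty$, then $\pi S^0(f)/\sqrt{\En_n(f)}$ converges to $\mathcal N(0,1)$. Hence no centering makes $S(f)$ tight.
\end{theorem}

By Lemma~\ref{l:geom} the kernel $\Gamma-\Lambda$ is bounded. The double integral in~\eqref{eq:var} is understood as $\En(f)+\iint(\Gamma-\Lambda)f'f'$. This is the Lebesgue integral whenever the latter converges absolutely, for instance if $f'\in L^p(0,K)$ with some $p>1$.

The main step is a non-asymptotic result. Let $\|f\|_{BV}$ be the total variation of $f$ on $[0,\infty)$.

\begin{theorem}\label{th:BV}
Assume \Cond. For all $n$, all $p\ge2$ and all left-continuous $f$ of bounded variation,
\begin{gather}
\|S^0(f)\|_{L^p}\le C_p\big(\sqrt{\En_n(f)}+\|f\|_{BV}\big),\label{eq:Lp}\\
|\E S^0(f)|+\big|\sqrt{\Var S(f)}-\pi^{-1}\sqrt{\En_n(f)}\big|\le C\|f\|_{BV}.\nonumber
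\end{gather}
The constants depend only on $m,\mu_4,p$. If $f_n$ are such functions and $\En_n(f_n)/\|f_n\|_{BV}^2\to\infty$, then $\pi S^0(f_n)/\sqrt{\En_n(f_n)}$ converges to $\mathcal N(0,1)$.
\end{theorem}

Since $\Gamma(x,y)+\log|x-y|$ is smooth on $(0,K)^2$, the form~\eqref{eq:var} extends to all functions in $H^{1/2}$ with compact support in $(0,K)$. The central limit theorem does not.

\begin{theorem}\label{th:counter}
Let $m\ge1$ and let the entries be independent uniform signs. There is a continuous $f\in H^{1/2}(\R)$ with compact support in $(0,K)$ such that no centering makes $S(f)$ tight.
\end{theorem}

\begin{remark}
In~\cite{GNT} it is assumed that $m=2$ and $\int(1+|t|^5)|\hat f(t)|\,dt<\infty$. Positivity of the variance formula is named there as an obstacle for larger $m$. The first term of~\eqref{eq:var} is nonnegative because $\Gamma$ is the Green function of a half-plane restricted to a curve.
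\end{remark}

\begin{remark}
For $m=2$ the $\kappa_4$ term of~\eqref{eq:var} agrees with~\cite{GNT}, but the first term differs from the one printed in the arXiv version of that paper. For $f(x)=x^2$ on $[0,K]$ the printed expression equals $276$ and ours equals $300$. In the Gaussian case, conditioning on the first factor and using Wishart moments also gives $224+76=300$.
\end{remark}

\begin{remark}
Two cases remain open. If $f$ has bounded variation, a singular continuous part and $\En(f)<\infty$, we obtain bounded moments but no limit law. Classes containing functions of unbounded variation, such as $C^{1/2+\varepsilon}$, are not covered.
\end{remark}

\subsection{Structure of the paper}
In Section~\ref{s:one} only one factor is random, and we approximate an eigenvalue count by a martingale with a bounded error. In Section~\ref{s:count} we apply this to the product and prove Theorem~\ref{th:BV} by induction on $m$. Theorems~\ref{th:main} and~\ref{th:counter} are proved in Section~\ref{s:gen}. Appendices~\ref{a:FC} and~\ref{a:aux} contain the facts about $G_m$ and the probabilistic tools.

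\subsection{Applications}
Theorem~\ref{th:main}(i) covers all Lipschitz functions, the powers $|x-a|^\alpha$ with any $\alpha>0$, and the entropy function $x\log x$. Theorem~\ref{th:BV} applied to indicators gives $\sup_x|\E F_n(x)-G_m(x)|\le C/n$. It also shows that for fixed $0<x<K$ the count $nF_n(x)$ is asymptotically Gaussian with variance $\pi^{-2}\log n$.

\subsection{History}
For $m=1$ see Bai and Silverstein~\cite{BS}, Lytova and Pastur~\cite{LP}, and Shcherbina~\cite{Sh}, who reached $H^{3/2+\varepsilon}$. Najim and Yao~\cite{NY} allow a general population covariance and smooth $f$. The closest work on products is~\cite{GNT}. Longer products were treated by Breuer and Duits~\cite{BD} for complex Ginibre factors, and by Gorin and Sun~\cite{GS}, who found logarithmic covariances for unitarily invariant factors. For traces of polynomials in Wigner matrices see~\cite{BM} and its references.

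Rough test functions have been studied mainly for Hermitian ensembles. Kopel~\cite{Ko} proved Johansson's criterion for the GUE. Sosoe and Wong~\cite{SW} reached $H^{1+\varepsilon}$ and $C^{1-\varepsilon}$ for Wigner matrices under strong moment assumptions. Landon and Sosoe~\cite{LS} reached $H^{1/2+\varepsilon}$ in the bulk for entries with smooth densities, and Zhang~\cite{Zh} did so for Gaussian $\beta$-ensembles. Normalization by a truncated $H^{1/2}$ norm is due to Diaconis and Evans~\cite{DE} for Haar unitary matrices and is conjectured for Wigner matrices in~\cite{LS}. For indicators see~\cite{Gu,BoMo,LS20}.

Adding rank-one terms along characteristics goes back to Marchenko and Pastur~\cite{MP}. In continuous time, characteristics were used on small scales in~\cite{HL,vSW,Bo}, and for products of two resolvents in~\cite{CES}. Section~\ref{s:one} is a discrete version of this method, arranged so that no logarithm is lost. The use of martingales over columns follows~\cite{BS}, and the passage from a dense class of test functions by an a priori bound follows~\cite{LP,Sh}.

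\subsection{Notations}
For a matrix, $\|\A\|$ is the operator norm, $\|\A\|_2$ the Hilbert--Schmidt norm and $\diag\A$ the diagonal part. Constants, including those in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $m,\mu_4,p$ unless stated otherwise. We write $Y=O_*(a)$ if $\|Y\|_{L^p}\le C_pa$ for every $p<\infty$. For sums $M,M'$ of martingale differences, $\langle M,M'\rangle$ is the sum of their conditional covariances. Logarithms and arguments are principal.

\section{The case of one random factor}\label{s:one}

Let $\xi_1,\dots,\xi_n$ be the columns of $\sqrt n\,\X^{(m)}$. We write $\E_k$ and $\Pb_k$ for conditioning on $\xi_1,\dots,\xi_k$. Let $\HH_0$ be an arbitrary nonrandom real symmetric operator on a nonzero subspace $\mathcal H\subset\R^n$ with orthogonal projection ${\bf P}$. Put
$$
\HH_k=\HH_0+\sum_{i\le k}{\bf P}\xi_i\xi_i^T{\bf P},\qquad g_k(\zeta)=\Tr(\zeta-\HH_k)^{-1}.
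$$
Inverses are taken in $\mathcal H$ and extended by zero. No constant in this section depends on $\HH_0$.

For $\zeta_0\in\C\setminus\R$ define
$$
c=\frac1{1-g_0(\zeta_0)},\quad\zeta_k=\zeta_0+kc,\quad s=\frac{|\imag c|}{|c|},\quad j_k=-\frac{\imag\zeta_k}{\imag c}=j_0-k,\quad\ell_k=s^2j_k .
$$
We call $(\zeta_k)$ a characteristic and follow it only while $\ell_k\ge L$, where $L$ is a large absolute constant. Note that $\ell_k=|\imag\zeta_k\,\imag g_0(\zeta_0)|$. Put
$$
\V_k=-c(\zeta_k-\HH_k)^{-1},\qquad\delta_k=c-1+\Tr\V_k,\qquad E_k=sj_k\delta_k .
$$
Then $\delta_0=0$ and $|E_k|=|\imag\zeta_k|\,|g_k(\zeta_k)-g_0(\zeta_0)|$. Primes refer to a second pair $(\HH_0',\zeta_0')$ with the same $\mathcal H$ and the same $\xi_i$.

\begin{theorem}\label{th:one}
Suppose that $\zeta_n=i\eta$ with $\eta>0$ and $L\le\ell_n\le4L$. Let $N$ be the number of positive eigenvalues of $\HH_n$. There is a sum $M$ of $n$ martingale differences, each bounded by $2\pi$, such that
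\begin{equation}\label{eq:N}
\pi N=\imag\big[\Tr\log(\zeta_0-\HH_0)+n(c-\log c)-\zeta_n(1-1/c)\big]+M+O_*(1).
\end{equation}
For two such pairs,
\begin{equation}\label{eq:MM}
\langle M,M'\rangle=\log\left|\frac{1-n\Tr\V_0\V_0'}{1-n\Tr\V_0\overline{\V_0'}}\right|+O_*(1).
\end{equation}
\end{theorem}

\subsection{One step}
In step $k$ we write $j=j_k$, $\xi=\xi_k$ and
\begin{gather*}
\V=-c(\zeta_k-\HH_{k-1})^{-1},\qquad\delta=c-1+\Tr\V,\\
Z=\xi^T\V\xi-\Tr\V,\qquad D=c+\xi^T\V\xi=1+\delta+Z .
\end{gather*}
Since $\V_{k-1}^{-1}=\V^{-1}+\I$ and $\V_k^{-1}=\V^{-1}+\xi\xi^T/c$ on $\mathcal H$,
\begin{equation}\label{eq:step}
\V_{k-1}=\V(\I+\V)^{-1},\qquad\V_k=\V-\frac{\V\xi\xi^T\V}D,\qquad\V_k\xi=\frac cD\V\xi .
\end{equation}
The eigenvalues of $\V$ and $\V_k$ on $\mathcal H$ have the form $c/(jc+t)$ with real $t$. Taking the imaginary part of $\Tr\V/c$ we get
\begin{equation}\label{eq:ward}
\|\V\|\le\frac1{js},\qquad\big|j\|\V\|_2^2-1\big|\le\frac{|\delta|}s,
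\end{equation}
and the same holds for $\V_k,\delta_k$. In particular the rank-one matrix $\V_k-\V$ has trace norm at most $2/(js)$.

Let $\tau$ be the first $k$ with $|E_k|>\ell_k^{1/4}$. On the predictable event $\{k\le\tau\}$, by~\eqref{eq:step} and~\eqref{eq:ward},
\begin{equation}\label{eq:apriori}
\|\V\|_2\le2\|\V_{k-1}\|_2\lesssim j^{-1/2},\quad\delta=\delta_{k-1}+O(1/j),\quad|\delta|\lesssim s\ell_k^{-3/4}\le j^{-1/2}.
\end{equation}
We take $L$ so large that $|\delta|\le1/4$ there. Put $\beta_k=\Pb_{k-1}(|Z|>1/4)$. By~\eqref{eq:qf}, on the same event,
\begin{equation}\label{eq:beta}
\beta_k\lesssim\|\V\|_2^4+\|\diag\V\|_2^2\lesssim1/j .
\end{equation}

For a predictable $\rho\ge0$ we write $\chi=\Rem(\rho)$ if
$$
|\chi|\le C\quad\text{and}\quad|\E_{k-1}\chi|+\E_{k-1}|\chi|^2\le C\rho/j .
$$
For a bounded $\chi$ it is enough that $\chi=\chi'+\chi''$ with $\E_{k-1}\chi'=0$ and $\E_{k-1}(|\chi'|^2+|\chi''|)\lesssim\rho/j$, because $|\chi|^2\lesssim|\chi'|^2+|\chi''|$. Such errors are summed by Lemma~\ref{l:rec}.

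\begin{lemma}\label{l:diag}
We have $\|\diag\V\|_2\,\ind\{k\le\tau\}=O_*(j_0^{-1/2}+(js)^{-1})$. Consequently $\sum_k\|\beta_k\ind\{k\le\tau\}\|_{L^p}\le C_p$.
\end{lemma}

\begin{proof}
Put $X_k=j_ks\diag(\V_k-\V_0)$ and $u=js\diag(\V\xi\xi^T\V)$. Then $X_k=\frac j{j+1}X_{k-1}+\chi_k$, where $\chi_k=js\diag(\V\V_{k-1})-u/D$ is bounded in the norm $\|\cdot\|_2$. For $k\le\tau$,
$$
\E_{k-1}\|u\|_2^2\lesssim j^2s^2\|\V\|^2\|\V\|_2^2\lesssim1/j,\qquad js\|\V^2-\V\V_{k-1}\|_2\lesssim1/j .
$$
Also $\E_{k-1}|D-1|^2+\beta_k\lesssim1/j$. Splitting according to whether $|Z|\le1/4$, we find that $\chi_k-(\E_{k-1}u-u)$ has conditional $L^1$ norm $O(1/j)$. Thus $\chi_k=\Rem(1)$, and Lemma~\ref{l:rec} with $a_k=1/j_k$ gives $X_k\ind\{k\le\tau\}=O_*(1)$. Since $\|\V_0\|_2=j_0^{-1/2}$, the first claim follows. The second follows from~\eqref{eq:beta}, as $k<j_0$ and $\ell_k\ge1$.
\end{proof}

\subsection{Two characteristics}
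Consider two characteristics, each in either half-plane, labelled so that $j_0\le j_0'$. Put
$$
s_*=\min(s,s'),\qquad\lambda_k=s_*^2j_k,\qquad Y=\Tr\V_0\V_0'.
$$
By~\eqref{eq:ward}, $|Y|\le(j_0j_0')^{-1/2}$. Define
$$
b_k^*=1-\frac{j_kY}{1-kY}=\frac{1-j_0Y}{1-kY},\qquad a_k=\frac{|1-kY|}{j_k}.
$$
Then $|1-b_k^*|\le1$, and $j_ka_k|b_k^*|$ does not depend on $k$. Hence
\begin{equation}\label{eq:weights}
a_{k-1}=a_k\Big|1-\frac{b_k^*}{j_k+1}\Big|\le a_k,\qquad a_i|b_i^*|^{1/2}\le2a_k\Big(\frac{j_k}{j_i}\Big)^{1/2}\quad(i\le k).
\end{equation}
The errors below carry the factor $|b_i^*|^{1/2}$, so the second inequality makes them summable over all scales.

\begin{lemma}\label{l:two}
If $\lambda_k\ge L$, then
$$
\Big(\Tr\V\V'-\frac Y{1-kY}\Big)\ind\{k\le\tau\wedge\tau'\}=O_*\big(j^{-1}\lambda_k^{-3/4}\big).
$$
\end{lemma}

\begin{proof}
We work on $\{k\le\tau\wedge\tau'\}$ and write $\lambda=\lambda_k$. Both $\V$ and $\V'$ have operator norm at most $1/(js_*)$ and Hilbert--Schmidt norm $O(j^{-1/2})$, and $|\delta|+|\delta'|\lesssim s_*\lambda^{-3/4}$. Put $\alpha=c/|c|$, so that $|\bar\alpha-\alpha|=2s$, and
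$$
\Theta=\bar\alpha\V-\alpha\V'-(\bar\alpha-\alpha)j\V\V',\qquad b=\frac{\Tr\Theta+\bar\alpha c-\alpha c'}{\bar\alpha-\alpha}.
$$
Define $\Theta_k,b_k$ in the same way from $\V_k,\V_k',j_k$. Then $b_0=b_0^*$ and
\begin{equation}\label{eq:b}
b=1-j\Tr\V\V'+\frac{\bar\alpha\delta-\alpha\delta'}{\bar\alpha-\alpha}=1-j\Tr\V\V'+O(\lambda^{-3/4}).
\end{equation}
Put $r=(|b|+\lambda^{-3/4})^{1/2}$; this is bounded.

The matrix $\U=\alpha\I+(\bar\alpha-\alpha)j\V$ has eigenvalues $\alpha(t+j\bar c)/(t+jc)$ on $\mathcal H$. It is therefore unitary, and $\Theta=\U(\bar\V-\V')$. By~\eqref{eq:ward}, \eqref{eq:b} and $j\le j'$,
\begin{equation}\label{eq:Theta}
j\|\Theta\|_2^2=j\|\V\|_2^2+j\|\V'\|_2^2-2j\re\Tr\V\V'\lesssim r^2 .
\end{equation}

Next, $\Theta=\V\B\V'$ with $\B=\bar\alpha(\V')^{-1}-\alpha\V^{-1}-(\bar\alpha-\alpha)j\I$. The corresponding middle factor is again $\B$ for $\Theta_{k-1}$, and it is $\B+(\bar\alpha/c'-\alpha/c)\xi\xi^T$ for $\Theta_k$. So~\eqref{eq:step} gives
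\begin{align}
(\bar\alpha-\alpha)(b-b_{k-1})&=\Tr\Theta(\V+\V')+O\big(r/(j^2s_*)\big),\label{eq:b1}\\
(\bar\alpha-\alpha)(b_k-b)&=-\frac{\xi^T\Theta\V\xi}D-\frac{\xi^T\V'\Theta\xi}{D'}+\frac{(\xi^T\Theta\xi+\bar\alpha c-\alpha c')\,\xi^T\V'\V\xi}{DD'}.\label{eq:b2}
\end{align}
By~\eqref{eq:b1}, $|b-b_{k-1}|\lesssim r/(js)$. The exact formula in~\eqref{eq:b} and the trace norm bound give $|b_k-b|\lesssim1/\lambda$. Hence $\lambda(b_k-b_{k-1})$ is bounded, which is all we use when $\max(|Z|,|Z'|)>1/4$.

On the complementary event multiply~\eqref{eq:b2} by $js_*$, which is at least $\lambda/|\bar\alpha-\alpha|$, and apply Lemma~\ref{l:ratio}. We take $v=1$ in the first two fractions and $v=js_*\xi^T\V'\V\xi$ in the third. The hypotheses follow from~\eqref{eq:Theta} and~\eqref{eq:qf}. In all three cases $|\E_{k-1}u\,\E_{k-1}v|\lesssim rs_*$, so replacing $1+\delta$ and $1+\delta'$ by $1$ costs $O(r\lambda^{1/4}/j)$. The main terms of the first two fractions cancel the trace in~\eqref{eq:b1}. The third contributes $\lambda b\Tr\V\V'$ to $\lambda(b_k-b_{k-1})$. Using~\eqref{eq:b} and the bound on $b-b_{k-1}$ we obtain
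$$
\lambda(b_k-b_{k-1})=\frac\lambda jb_{k-1}(1-b_{k-1})+\Rem\big(\lambda^{1/4}r+j\beta_k+j\beta_k'\big).
$$
On the other hand $b_k^*-b_{k-1}^*=b_{k-1}^*(1-b_{k-1}^*)/j+O(|b_k^*|/j^2)$. Thus $X_k=\lambda_k(b_k-b_k^*)$ satisfies $X_0=0$ and
\begin{gather*}
X_k=\Big(1-\frac{b_{k-1}+b_{k-1}^*}{j+1}\Big)X_{k-1}+\Rem(\rho_k),\\
\rho_k=\lambda^{1/4}|b_k^*|^{1/2}+\lambda^{-1/4}|X_{k-1}|^{1/2}+\lambda^{-1/8}+j\beta_k+j\beta_k'.
\end{gather*}
Since $|1-b_{k-1}|\le1+C\lambda^{-3/4}$, the coefficient of $X_{k-1}$ has modulus at most $(1+C\lambda^{-3/4}/j)a_{k-1}/a_k$. Also $\sum_k\lambda_k^{-\gamma}/j_k\le C_\gamma$ for each $\gamma>0$. Let
$$
A=\max_k\lambda_k^{-1/4}\|X_k\ind\{k\le\tau\wedge\tau'\}\|_{L^p}<\infty .
$$
Lemma~\ref{l:rec}, \eqref{eq:weights} and Lemma~\ref{l:diag} give $A\le C_p(1+\sqrt A)$, so $A\le C_p$. Therefore
\begin{equation}\label{eq:bb}
(b-b_k^*)\ind\{k\le\tau\wedge\tau'\}=O_*(\lambda^{-3/4}),
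\end{equation}
and~\eqref{eq:b} completes the proof.
\end{proof}

\subsection{Removal of the stopping time}
We use the following classical property of the Marchenko--Pastur equation~\cite{MP,SB}. For every $k$ and $\zeta\in\C_+$ there is exactly one $\zeta_0\in\C_+$ with $\zeta_k=\zeta$. Moreover $g_k^*(\zeta):=g_0(\zeta_0)$ has the form $\int(\zeta-t)^{-1}d\mu(t)$ with a positive measure $\mu$ of mass $\dim\mathcal H$.

\begin{lemma}\label{l:local}
If $\ell_k\ge L$, then $\Pb(\tau\le k)\le C_p\ell_k^{-p}$ for every $p$. For all $k\le n$ and all $\zeta\in\C_+$,
$$
g_k(\zeta)-g_k^*(\zeta)=O_*(1/\imag\zeta).
$$
\end{lemma}

\begin{proof}
Take the two characteristics above equal and put $\Q=\V-j\V^2$. Then $\Theta=(\bar\alpha-\alpha)\Q$ and $b=c+\Tr\Q$. From~\eqref{eq:step},
$$
j\delta_k=j\delta-1+\frac{c+\xi^T\Q\xi}D,\qquad(j+1)\delta_{k-1}=j\delta-1+b-\Tr\V_{k-1}\Q .
$$
For $k\le\tau$ the increment $E_k-E_{k-1}=sj(\delta_k-\delta_{k-1})-s\delta_{k-1}$ is bounded, and $s\|\Q\|_2\lesssim rj^{-1/2}$ by~\eqref{eq:Theta}. Lemma~\ref{l:ratio} with $u=s(c+\xi^T\Q\xi)$ gives
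$$
E_k-E_{k-1}=-\frac{sb\delta}{1+\delta}+\Rem(r+j\beta_k).
$$
By~\eqref{eq:apriori}, $s\delta/(1+\delta)=E_{k-1}/(j+1)+O(1/j)$. Hence
$$
E_k=\Big(1-\frac{b_k^*}{j+1}\Big)E_{k-1}+\Rem\big(r+\ell_k^{1/4}|b-b_k^*|+j\beta_k\big).
$$
By~\eqref{eq:bb} the first two terms inside $\Rem$ are $O_*(|b_k^*|^{1/2}+\ell_k^{-3/8})$. Lemma~\ref{l:rec} and~\eqref{eq:weights} yield $\max_{i\le k\wedge\tau}a_i|E_i|=O_*(a_k)$. If $j_k\le j_i\le2j_k$, then $a_i\asymp a_k$. So $\tau$ falls in this range of $i$ with probability at most $C_p\ell_k^{-p}$. Summing over dyadic ranges proves the first claim. We also get
\begin{equation}\label{eq:tail}
\Pb(|E_k|>t)\le C_pt^{-p}\qquad\text{for }L\le t\le\ell_k .
\end{equation}

Now put $e(\zeta)=\imag\zeta\,|g_k(\zeta)-g_k^*(\zeta)|$ and $\ell(\zeta)=\imag\zeta\,|\imag g_k^*(\zeta)|$. We show that $\Pb(e(\zeta)>4t)\le C_pt^{-p}$ for all $t\ge L$. For $t\le\ell(\zeta)$ this is~\eqref{eq:tail}. For $t\ge\dim\mathcal H$ it holds since $e\le2\dim\mathcal H$. In the remaining case there is a point $\tilde\zeta$ vertically above $\zeta$ with $\ell(\tilde\zeta)=t$. The transform $g$ of any positive measure satisfies
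$$
\imag\zeta\,|g(\zeta)-g(\tilde\zeta)|\le\imag\tilde\zeta\,|\imag g(\tilde\zeta)|,
$$
because $|\tilde\zeta-x|/|\zeta-x|\le\imag\tilde\zeta/\imag\zeta$ for real $x$. Thus $e(\zeta)\le2t+2e(\tilde\zeta)$, and~\eqref{eq:tail} applies at $\tilde\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:one}]
By Lemma~\ref{l:local}, $E_k=O_*(1)$. So $\|\V\|_2=O_*(j^{-1/2})$ and $\delta=O_*(1/(js))$. The same lemma and the Cauchy--Schwarz inequality remove the indicators in Lemmas~\ref{l:diag} and~\ref{l:two}. In particular
\begin{equation}\label{eq:eps}
\epsilon_k:=|\delta|+\|\diag\V\|_2+\|\V\|_2^2=O_*\big(j_0^{-1/2}+j_n^{1/2}/j_k\big).
\end{equation}
Moreover, for characteristics in either half-plane with $\ell_n,\ell_n'\ge L$,
\begin{equation}\label{eq:sum}
\sum_{k=1}^n\Tr\V\V'=\sum_{k=1}^n\frac Y{1-kY}+O_*(1)=-\log(1-nY)+O_*(1).
\end{equation}
Indeed, Lemma~\ref{l:two} handles the terms with $\lambda_k\ge L$. For the others $j_k<j_n'$ and both summands are $O_*((j_kj_n')^{-1/2})$, so their sum is $O_*(1)$. Since $n|Y|<1$, the imaginary part of~\eqref{eq:sum} is $O_*(1)$.

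Put $M=\sum_k(\arg D-\E_{k-1}\arg D)$ and $\psi(u)=\arg(1+u)-\imag u$. For all $u\ne-1$,
$$
|\psi(u)|\lesssim\min(|u|,|u|^2),\qquad|\psi(u)+\tfrac12\imag u^2|\lesssim\min(|u|^2,|u|^3).
$$
Take $u=\delta+Z$. In these minima use the higher power for the off-diagonal part of $Z$ and the lower power for the rest of $u$. By~\eqref{eq:cov} and~\eqref{eq:qf},
\begin{equation}\label{eq:psi}
\E_{k-1}\psi^2\lesssim\epsilon_k^2,\qquad\E_{k-1}\psi=-\imag\Tr\V^2+O(\epsilon_k^2+\|\V\|_2^3).
\end{equation}
So the conditional covariance of $\arg D$ and $\arg D'$ equals
$$
\re\Tr\V(\overline{\V'}-\V')+O\big(\epsilon_k\|\V'\|_2+\epsilon_k'\|\V\|_2+\epsilon_k\epsilon_k'\big).
$$
By~\eqref{eq:eps} and $j_k,j_k'\ge n-k+1$, the errors sum to $O_*(1)$. Now~\eqref{eq:sum} gives~\eqref{eq:MM}.

Let $J_k=\imag\Tr\log(\zeta_k-\HH_k)$. By interlacing, adding $\xi\xi^T$ at fixed $\zeta_k$ increases this quantity by $\arg(D/c)\in[0,\pi)$. Therefore
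\begin{align*}
J_k-J_{k-1}&=\arg D-\arg c-\imag\Tr\log(\I+\V)\\
&=\imag(c-\log c)+\arg D-\imag\delta+\tfrac12\imag\Tr\V^2+O(\|\V\|\,\|\V\|_2^2).
\end{align*}
Summing and using \eqref{eq:eps}--\eqref{eq:psi} we get $J_n=J_0+n\imag(c-\log c)+M+O_*(1)$. Finally, for real $t$,
$$
\pi\ind\{t>0\}=\imag\Big[\log(i\eta-t)-\frac{i\eta}{i\eta-t}\Big]+O\Big(\frac{\eta^2}{t^2+\eta^2}\Big).
$$
Hence $\pi N=J_n-\imag\zeta_ng_0(\zeta_0)+O(\ell_n+|E_n|)$, which gives~\eqref{eq:N}.
\end{proof}

\section{The case of the counting function}\label{s:count}

Put $N(x)=\#\{k:s_k^2>x\}$ and $\Delta(x)=N(x)-n(1-G_m(x))$. We include $\X^{(1)},\dots,\X^{(m-1)}$ in the initial $\sigma$-field of the filtration of Section~\ref{s:one}.

\begin{theorem}\label{th:count}
Assume \Cond. There are sums $M(x)$ of $n$ martingale differences, bounded by $2\pi$ and measurable in $x$, such that uniformly in $x,y\ge0$
$$
\pi\Delta(x)=M(x)+O_*(1),\qquad\langle M(x),M(y)\rangle=\Lambda_n(x,y)+O_*(1).
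$$
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{th:count} implies Theorem~\ref{th:BV} for the same $m$]
We have $S^0(f)=\int\Delta\,df$ and, by Fubini's theorem, $\iint\Lambda_n\,df\,df=\En_n(f)$. Put $M_f=\int M\,df$. Minkowski's inequality gives
$$
\pi S^0(f)=M_f+O_*(\|f\|_{BV}),\qquad\langle M_f,M_f\rangle=\En_n(f)+O_*(\|f\|_{BV}^2).
$$
The differences of $M_f$ are bounded by $2\pi\|f\|_{BV}$. All claims now follow from~\eqref{eq:Ros} and the martingale central limit theorem.
\end{proof}

The rest of this section proves Theorem~\ref{th:count} by induction on $m$. Let $\A=\X^{(1)}\cdots\X^{(m-1)}$ and $\T=\A^T\A$. For $m=1$ put $\T=\I$ and $K_0=1$, and let $G_0$ be the unit mass at $1$. Suppose that $\|h\|_{BV}\lesssim R$ and, for some $a,a'>0$,
$$
|h'(t)|\lesssim R\big(a(a+t)^{-2}+a'(a'+t)^{-2}\big)\quad\text{on }[0,K_{m-1}].
$$
Then the energy $\En$ of $h$ on this interval is $O(R^2)$. Theorem~\ref{th:BV} for $m-1$ factors gives
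\begin{equation}\label{eq:ind}
\Tr h(\T)-n\int h\,dG_{m-1}=O_*(R).
\end{equation}
For $m=1$ the left side vanishes. This is the only use of the induction hypothesis.

Fix $0<x<K$ and condition on $\T$. Let $\mathcal H$ be the range of $\T$ and $\HH_0=-nx\T^{-1}$. By Sylvester's law of inertia, $\HH_n$ has exactly $N(x)$ positive eigenvalues. We use the notation $\theta,\bar\theta,c_x,\omega_x,d(x),\nu(x)$ of Appendix~\ref{a:FC} and the estimates of Lemma~\ref{l:geom}.

\subsection{Choice of the characteristic}
Put $\hat w(\omega)=n^{-1}\Tr\T(\omega-\T)^{-1}$ and
$$
\Phi(u)=1+w_{m-1}(x/u)-u,\qquad\hat\Phi(u)=1+\hat w(x/u)-u .
$$
Let $u$ be within a small multiple of $\bar\theta$ of $c_x$, and $\omega=x/u$. Then $|\omega-t|\gtrsim|\omega|+t$ on $[0,K_{m-1}]$, and~\eqref{eq:w} gives
\begin{equation}\label{eq:mass}
\int\frac{|\omega|\,dG_{m-1}(t)}{|\omega|+t}=1+w_{m-1}(-|\omega|)\le|\omega|^{1/m}\lesssim\bar\theta .
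\end{equation}
So $\Phi=O(\bar\theta)$ there, and $\Phi''=O(1/\bar\theta)$ on a disc of half the radius. By~\eqref{eq:sub} and~\eqref{eq:w},
$$
\Phi(c_x)=0,\qquad|\Phi'(c_x)|=\left|\frac{1-mw(x)}{1-(m-1)w(x)}\right|\asymp\theta .
$$
Hence $|\Phi(u)|\asymp\theta|u-c_x|$ on the disc $\mathcal D_x=\{|u-c_x|\le\varepsilon_0\theta\bar\theta\}$, for a small constant $\varepsilon_0$.

On the doubled disc $\imag\omega\asymp\theta|\omega|$. So~\eqref{eq:ind} applies to $h(t)=t/(\omega-t)$ with $R=1/\theta$, and Cauchy's formula gives
$$
B:=1+n\theta\sup_{\mathcal D_x}|\hat\Phi-\Phi|=O_*(1).
$$
Let $\mathcal G_x=\{B\le\varepsilon_1\nu(x)\}$ with a sufficiently small constant $\varepsilon_1$. Put $\eta=2L/\imag(1/c_x)\asymp\bar\theta/\theta$ and $\epsilon=i\eta/n$, so that $|\epsilon/u|\asymp1/(n\theta)$ on $\mathcal D_x$. Recall that $\nu(x)\asymp n\theta^3\bar\theta$. On $\mathcal G_x$, Rouch\'e's theorem gives exactly one $u\in\mathcal D_x$ with
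\begin{equation}\label{eq:u}
\hat\Phi(u)=\frac\epsilon{u+\epsilon},\qquad\text{and then}\qquad|u-c_x|\lesssim\frac B{n\theta^2}.
\end{equation}
Take $\zeta_0=-nu$. Then $g_0(\zeta_0)=\hat w(x/u)/u$, so~\eqref{eq:u} says that $c=u+\epsilon$ and $\zeta_n=i\eta$. Since $|c-c_x|\lesssim\varepsilon_1\theta\bar\theta$, we have $s\asymp\theta$ and $\ell_n=\eta\imag(1/c)\in[L,4L]$.

On $\mathcal G_x$ let $M(x)$ be the martingale of Theorem~\ref{th:one}. Off $\mathcal G_x$ put $M(x)=0$. For $x\notin(0,K)$ put $\mathcal G_x=\emptyset$.

\subsection{The main term}
Put $F(v)=n^{-1}\Tr\log(\I-v\T/x)+v-\log v$, so that $F'(v)=-\hat\Phi(v)/v$. On $\mathcal G_x$ the first term in~\eqref{eq:N} equals
$$
n\imag F(u)+O(n|\epsilon/u|^2)=n\imag F(u)+O(1).
$$
Between $c_x$ and $u$ we have $|\hat\Phi|\lesssim B/(n\theta)$. Thus $n|F(u)-F(c_x)|\lesssim B^2/\nu(x)\lesssim B$. Apply~\eqref{eq:ind} to $h(t)=\arg(1-t/\omega_x)$ with $R=1$, and then use~\eqref{eq:sub}. This gives
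$$
n\imag F(c_x)=n\imag\mathcal L_m(x+i0)+O_*(1)=\pi n(1-G_m(x))+O_*(1).
$$
We have proved
\begin{equation}\label{eq:good1}
(\pi\Delta(x)-M(x))\ind\{\mathcal G_x\}=O_*(1).
\end{equation}

\subsection{The covariance}
Let primes refer to $y$. We work on $\mathcal G_x\cap\mathcal G_y$ and put $\gamma=n^{-1}\min(\theta,\theta')^{-2}\lesssim1$. With $\omega=x/u$ and $\omega'=y/u'$,
$$
nY=n\Tr\V_0\V_0'=\frac{cc'}{uu'}\,\frac1n\Tr\frac{\T^2}{(\omega-\T)(\omega'-\T)}.
$$
Since $n|Y|<1$, dropping the factor $cc'/(uu')$ costs $O(\gamma)$. Replacing the normalized trace by the integral against $G_{m-1}$ costs $O_*(\gamma)$, by~\eqref{eq:ind} with $R=1/(\theta\theta')$ and Cauchy's formula in $u,u'$. By~\eqref{eq:mass} this integral has bounded derivatives in $u$ and $u'$. So~\eqref{eq:u} and~\eqref{eq:sub2} give
$$
1-nY=\frac{x-y}{\omega_x-\omega_y}+O_*(\gamma),
$$
the quotient being defined by continuity for $x=y$. Also $j_0-n\asymp\theta^{-2}$ and $j_0'-n\asymp(\theta')^{-2}$, whence $|1-nY|\ge1-n(j_0j_0')^{-1/2}\gtrsim\gamma$. These two estimates show that
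$$
\log|1-nY|=\log\Big(\Big|\frac{x-y}{\omega_x-\omega_y}\Big|+\gamma\Big)+O_*(1).
$$
The same argument applies to $\overline{\V_0'}$. By~\eqref{eq:MM},
$$
\langle M(x),M(y)\rangle=\log\frac{|x-y|/|\omega_x-\omega_y|+\gamma}{|x-y|/|\omega_x-\bar\omega_y|+\gamma}+O_*(1).
$$
Put $d=\min(d(x),d(y))$ and $\nu=\min(\nu(x),\nu(y))$. If $|x-y|>d$, both the logarithm and $\Lambda_n(x,y)$ are bounded, by Lemma~\ref{l:geom}(c),(d). Otherwise $|\omega_x-\bar\omega_y|\asymp d/(\theta\bar\theta)$ and $\gamma\asymp\theta\bar\theta/\nu$. The numerator is then of order $\theta\bar\theta$ and the denominator of order $\theta\bar\theta(|x-y|/d+1/\nu)$. In both cases Lemma~\ref{l:geom}(d) gives
\begin{equation}\label{eq:good2}
\big(\langle M(x),M(y)\rangle-\Lambda_n(x,y)\big)\ind\{\mathcal G_x\cap\mathcal G_y\}=O_*(1).
\end{equation}

\subsection{The exceptional events}
Since $B=O_*(1)$, we have $\Pb(\mathcal G_x^c)\le C_p(1+\nu(x))^{-p}$. As $\Lambda_n(x,y)\lesssim\log(2+\nu)$, the indicator in~\eqref{eq:good2} may be dropped. By \eqref{eq:good1}, \eqref{eq:good2} and~\eqref{eq:Ros},
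$$
\Pb(|\Delta(y)|>\nu(y))\le C_p\nu(y)^{-p}\qquad\text{whenever }\nu(y)\ge1 .
$$
Let $x\ge0$ and $\max(1,\nu(x))\le t\le n/2$. Choose $y$ with $\nu(y)=t$ on the same side of the median of $G_m$ as $x$. Monotonicity of $N$ gives $|\Delta(x)|\le t+|\Delta(y)|$. So $\Pb(|\Delta(x)|>2t)\le C_pt^{-p}$, and this is trivial for $t>n/2$. Hence $\Delta(x)=O_*(1+\nu(x))$. The Cauchy--Schwarz inequality now gives $\Delta(x)\ind\{\mathcal G_x^c\}=O_*(1)$. Theorems~\ref{th:count} and~\ref{th:BV} are proved.\qed

\section{The general case}\label{s:gen}

\subsection{Logarithmic test functions}
For $z,z'<0$ put $f_z(x)=\log(1-x/z)$, $w=w_m(z)$, $w'=w_m(z')$ and
$$
\mathcal K(z,z')=\log\frac{1/w-1/w'}{z-z'}.
$$
By~\eqref{eq:w}, $\mathcal K(z,z)=-m\log(1+w)-\log(1-mw)$.

\begin{lemma}\label{l:log}
Assume \Cond{} and~\eqref{eq:Lind}. The finite-dimensional distributions of $S^0(f_z)$, $z<0$, converge to those of a Gaussian process with mean $-\frac12\mathcal K(z,z)-\frac12m\kappa_4w^2$ and covariance $2\mathcal K(z,z')+m\kappa_4ww'$.
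\end{lemma}

\begin{proof}
Put $c=1+w\in(0,1)$, $z_q=c^{q+1}/w$ and $\A_q=\X^{(1)}\cdots\X^{(q)}$. Let
$$
S_q=\log\det(\I-\A_q\A_q^T/z_q)-n\mathcal L_q(z_q).
$$
Then $S_0=0$ and $S_m=S^0(f_z)$. Fix $q\ge1$. Let $\xi_k$ be the columns of $\sqrt n\,\X^{(q)}$, and put
$$
\T=\A_{q-1}^T\A_{q-1},\qquad\HH_0=-nz_q\T^{-1},\qquad\zeta_k=(k-n)c .
$$
Define $\V_k,\V,\delta_k,\delta,Z,D$ as in Section~\ref{s:one}, with the present $c$. The identities~\eqref{eq:step} remain true. Now $\V\ge0$, $D\ge c$, $\|\V\|\le\|\T\|/(n|z_q|)$ and $n\V_0=\T(\T-z_{q-1})^{-1}$. By Theorem~\ref{th:BV}, \eqref{eq:sub} and~\eqref{eq:sub2},
$$
\delta_0=O_*(1/n),\qquad n\Tr\V_0\V_0'=h+O_*(1/n),\qquad h=1-\frac{z_q-z_q'}{z_{q-1}-z_{q-1}'}\in(0,1).
$$
Lata\l a's theorem~\cite{La} gives $\E\|\X^{(i)}\|\le C$ under \Cond. We may therefore condition on $\T$ in a set of probability arbitrarily close to one, on which $\|\T\|$ is bounded and the two errors above are $O(1/n)$. In this proof constants may depend on this set and on $z,z'$.

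Let $\U_k=\V_k-\V_{k-1}=\V\V_{k-1}-\V\xi\xi^T\V/D$. Expanding $1/D$ around $1/(1+\delta)$ and using~\eqref{eq:qf} we get
$$
|\E_{k-1}\Tr\U_k|\lesssim\frac{|\delta|}n+\frac1{n^2},\qquad\E_{k-1}(\Tr\U_k)^2\lesssim\frac{\delta^2}{n^2}+\frac1{n^3}.
$$
Since $\delta=\delta_{k-1}+O(1/n)$, it follows that $\E\delta_k^2\le(1+C/n)\E\delta_{k-1}^2+Cn^{-3}$. Thus $\E\delta_k^2=O(n^{-2})$.

For $Y_k=\Tr\V_k\V_k'$ the identities~\eqref{eq:step} give
$$
Y_k-Y_{k-1}=\Tr\V\V'(\V+\V')-\frac{\xi^T\V\V'\V\xi}D-\frac{\xi^T\V'\V\V'\xi}{D'}+\frac{(\xi^T\V\V'\xi)^2}{DD'}+O(n^{-3}).
$$
By~\eqref{eq:qf} this equals $Y_{k-1}^2$ up to an error $O(n^{-5/2})$ in $L^1$. As $nY_k$ is bounded, Gronwall's lemma gives $nY_k=h/(1-hk/n)+O(n^{-1/2})$ in $L^1$. Hence, in probability,
\begin{equation}\label{eq:lim1}
\sum_k\Tr\V\V'\to-\log(1-h)=\log\frac{z_{q-1}-z_{q-1}'}{z_q-z_q'}.
\end{equation}

In the same way $\E_{k-1}\|\diag\U_k\|_2^2\lesssim n^{-3}$ and $\|\E_{k-1}\diag\U_k\|_2\lesssim n^{-3/2}|\delta|+n^{-2}$. So $\|\diag(\V_k-\V_0)\|_2=O(1/n)$ in $L^2$. The numbers $n(\V_0)_{aa}$ lie in $[0,1]$ and tend to $-w$ in probability, uniformly in $a$. For $q=1$ they equal $-w$. For $q\ge2$ reorder the columns of $\X^{(q-1)}$ so that $a=n$. In the notation of the last step for the factor $q-1$, the number in question is $\xi^T\HH_n^{-1}\xi=1-c/D$, and $D\to1$. Consequently
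\begin{equation}\label{eq:lim2}
\sum_k\sum_aV_{aa}V_{aa}'\to ww'.
\end{equation}

The martingale differences $Z$ satisfy Lindeberg's condition. To see this, split each squared coordinate of $\xi$ in the diagonal part of $Z$ at the level $t^2n$, and center both parts. By~\eqref{eq:Lind} the large parts have total variance $o(1)$. The fourth moments of what remains of the $Z$ have sum $O(1/n+t^4)$, and $t$ is arbitrary.

Since $\det\HH_n/\det\HH_0$ and $\det(nc+\HH_0)/\det\HH_0$ are the determinants in $S_q$ and $S_{q-1}$, \eqref{eq:step} and~\eqref{eq:sub} give
\begin{align*}
S_q-S_{q-1}&=\sum_k\big[\log D-\Tr\log(\I+\V)-w\big]\\
&=\sum_k\big[Z-\tfrac12\E_{k-1}Z^2+\tfrac12\Tr\V^2\big]+o(1)
\end{align*}
in probability. Sum over $q$. As $z_0=1+1/w$, the limits~\eqref{eq:lim1} add up to $\mathcal K(z,z')$. The lemma follows from \eqref{eq:cov}, \eqref{eq:lim2} and the martingale central limit theorem for the $mn$ columns.
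\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $\Psi$ be analytic off $[0,K]$, real on the rest of $\R$ and zero at infinity. Suppose it is continuous up to the cut apart from finitely many logarithmic singularities. Since $f_z'(x)=1/(x-z)$, Cauchy's formula reads
$$
\Psi(z)=\frac1\pi\int_0^Kf_z'(x)\imag\Psi(x+i0)\,dx .
$$
This shows that the mean in Lemma~\ref{l:log} is $\mathfrak m(f_z)$. The function $w_m$ is injective by~\eqref{eq:w}, so the formula applies to $\mathcal K(\cdot,z')$. It applies once more to
$$
z'\mapsto\imag\mathcal K(x+i0,z')=\frac1{2i}\log\frac{1/w(x)-1/w'}{1/\overline{w(x)}-1/w'},
$$
continued analytically from $z'<0$ with value $0$ at infinity. The imaginary part of this function at $y+i0$ is $\frac12\Gamma(x,y)$. Also $w=-\int xf_z'\,dG_m$. So the covariance in Lemma~\ref{l:log} is the bilinear form of~\eqref{eq:var}.

Let $\mathcal F$ be the space of locally absolutely continuous $f$ on $[0,\infty)$ with
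$$
\|f\|_{\mathcal F}=\|f'\|_{L^1(0,\infty)}+\sqrt{\En(f)}<\infty .
$$
Both $\mathfrak m$ and $\sigma^2$ are continuous on $\mathcal F$, and $S^0(f)=O_*(\|f\|_{\mathcal F})$ by~\eqref{eq:Lp}. We claim that the span of the functions $f_z-f_{-1}$, $z<0$, is dense in $\mathcal F$ modulo constants.

The even periodic extension of $f|_{[0,K]}$ lies in $W^{1,1}\cap H^{1/2}$ of the circle, and its Fej\'er means converge in both norms. So we may assume $f'\in L^2(0,K)$. As $\En(f)\lesssim\|f'\|_{L^2(0,K)}^2$, it suffices to approximate $f'$ in $L^1(0,\infty)\cap L^2(0,K)$. A functional on this space is given by some $\varphi\in L^\infty(0,\infty)+L^2(0,K)$. If it annihilates all $f_z'-f_{-1}'$, then the Stieltjes transform of $\varphi(x)/(1+x)$ vanishes on the negative axis, so $\varphi=0$. The claim follows from the Hahn--Banach theorem.

Lemma~\ref{l:log} and~\eqref{eq:Lp} now give (i), with convergence of all moments, for every $f\in\mathcal F$. Apply this to a Lipschitz function $h\ge0$ equal to $0$ on $[0,K]$ and to $1$ on $[K+\varepsilon,\infty)$. We get $N(K+\varepsilon)\le S^0(h)\to0$ in every $L^p$. So a general $f$ may be replaced by $f(\min(x,K+\varepsilon))$. This proves (i), and (ii) follows from Theorem~\ref{th:BV}.\qed

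\subsection{Proof of Theorem~\ref{th:counter}}
Let $\mathcal B$ be the Banach space of continuous functions in $H^{1/2}(\R)$ supported in $[1/2,3]$, with norm $\|f\|_\infty+\|f\|_{H^{1/2}}$. For each $n$ the possible values of the $s_k^2$ form a finite set $\Sigma_n$. As $t\to0$, the bump
$$
\min\big(1,\log_+(t/|x|)/\log(1/t)\big)
$$
tends to zero in $H^{1/2}$, because it is the trace of a planar function with Dirichlet integral $2\pi/\log(1/t)$. Summing disjoint translates of it we find $h_n\in\mathcal B$ with $\|h_n\|_{\mathcal B}\le2$ and $h_n=\ind_{(1,2]}$ on $\Sigma_n$.

Let $\tilde S(f)$ be the difference of two independent copies of $S(f)$. Suppose it is tight for every $f\in\mathcal B$. Then the closed sets $\{f:\sup_n\Pb(|\tilde S(f)|>R)\le1/4\}$, $R\in\mathbb N$, cover $\mathcal B$. By Baire's theorem one of them contains a ball. Hence for some $R'$ we have $\Pb(|\tilde S(h_n)|>R')\le1/2$ for all $n$. But $\tilde S(h_n)=\tilde S(\ind_{(1,2]})$ and $\En(\ind_{(1,2]})=\infty$. By Theorem~\ref{th:BV} this probability tends to one, a contradiction.\qed

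\appendix

\section{The Fuss--Catalan law}\label{a:FC}

Put $\mathcal L_q(z)=\int\log(1-t/z)\,dG_q(t)$. Let $z\notin[0,\infty)$, $w=w_q(z)$ and $\omega=z/(1+w)$. Then
\begin{equation}\label{eq:sub}
w_{q-1}(\omega)=w,\qquad\mathcal L_q(z)=\mathcal L_{q-1}(\omega)+w-\log(1+w).
\end{equation}
Near infinity this follows from~\eqref{eq:w} and $z\mathcal L_q'=w_q$. It extends by analyticity, since $1/\omega=\int(z-t)^{-1}dG_q(t)$ stays off $[0,\infty)$. Partial fractions then give
\begin{equation}\label{eq:sub2}
\int\frac{t^2\,dG_{q-1}(t)}{(\omega-t)(\omega'-t)}=\frac{\omega w-\omega'w'}{\omega'-\omega}=1-\frac{z-z'}{\omega-\omega'}.
\end{equation}
Both identities extend to the boundary values on $(0,K_q)$.

We use the known trigonometric parametrization of $G_m$, see~\cite{HM}. With $0<\theta<\pi$ and $\phi=\theta/(m+1)$,
\begin{equation}\label{eq:param}
x=\frac{\sin^{m+1}\theta}{\sin\phi\,\sin^mm\phi},\qquad w(x)=\frac{\sin\phi}{\sin m\phi}e^{-i\theta},\qquad c_x:=1+w(x)=\frac{\sin\theta}{\sin m\phi}e^{-i\phi}.
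\end{equation}
This is the branch of~\eqref{eq:w} in the lower half-plane that tends to $w_m(K)=1/m$. Put $\bar\theta=\pi-\theta$ and
$$
\omega_x=x/c_x,\qquad d(x)=\min(x,K-x),\qquad\nu(x)=n\min(G_m(x),1-G_m(x)).
$$

\begin{lemma}\label{l:geom}
Let $x,y\in(0,K)$, $d=\min(d(x),d(y))$ and $\nu=\min(\nu(x),\nu(y))$.

{\rm(a)} $|c_x|\asymp\bar\theta$, $|\omega_x|\asymp\bar\theta^m$, $|1-mw(x)|\asymp\theta$, $|1-(m-1)w(x)|\asymp1$, $d(x)\asymp\theta^2\bar\theta^{m+1}$ and $\nu(x)\asymp n\theta^3\bar\theta\asymp n\,d(x)G_m'(x)$.

{\rm(b)} $|\omega_x-t|\gtrsim|\omega_x|+t$ for $0\le t\le K_{m-1}$.

{\rm(c)} For $x\ne y$, $\;e^{\Gamma(x,y)}\asymp|\omega_x-\bar\omega_y|/|\omega_x-\omega_y|\asymp1+d/|x-y|$.

{\rm(d)} $\Lambda_n(x,y)=\log_+\big[(|x-y|/d+1/\nu)^{-1}\big]+O(1)$. The same holds for $\Lambda$ with $\nu=\infty$.
\end{lemma}

\begin{proof}
(a) These estimates follow from~\eqref{eq:param}, from $G_m'(x)=|\imag w(x)|/(\pi x)$, and from $d\log x/dw=(mw-1)/(w(1+w))$, which gives $|dx/d\theta|\asymp\theta\bar\theta^m$.

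(b) We have $\arg\omega_x=\phi\in(0,\pi/2)$, which settles the claim unless $\theta$ is small. As $\theta\to0$, $\omega_x\to(m+1)^m/m^{m-1}>K_{m-1}$.

(c) Both $\bar c_x$ and $\omega_x$ have the form $Re^{i\phi}$, where $\log R$ is a positive multiple of $\log\bar\theta$ plus a Lipschitz function of $\theta$. For such a curve the square of the ratio in question equals
$$
1+\frac{\sin\phi\,\sin\phi'}{\sinh^2(\frac12\log(R/R'))+\sin^2(\frac12(\phi-\phi'))},
$$
and $|\log(R/R')|+|\phi-\phi'|\asymp l:=|\log(\bar\theta/\bar\theta')|$. If $|x-y|\le d$, then $\theta\asymp\theta'$, $\bar\theta\asymp\bar\theta'$ and $l\asymp\theta|x-y|/d$. Otherwise $\theta/\theta'$ or $\bar\theta/\bar\theta'$ is bounded away from $1$, so $l^2\gtrsim\theta\theta'$.

(d) Let $x\le y$, so that $d=\min(x,K-y)$. For given $t=v-u$, the set of $u$ with $0<u\le x\le y<v<K$ has measure at most $d$. If $t\le d$, its measure is $(t-|x-y|)_+$. So $t>d/2$ contributes $O(1)$. For $t\le d/2$ we have $G_m'\asymp\nu/(nd)$ on $(u,v)$, and the condition defining $\Pi_n$ cuts $t$ off at a value of order $d/\nu$. Integration in $t$ gives the claim.
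\end{proof}

\section{Auxiliary lemmas}\label{a:aux}

Let $\xi$ have independent coordinates satisfying \Cond. For nonrandom complex symmetric $\B,\B'$,
\begin{equation}\label{eq:cov}
\E(\xi^T\B\xi-\Tr\B)(\xi^T\B'\xi-\Tr\B')=2\Tr\B\B'+\kappa_4\sum_aB_{aa}B_{aa}'.
\end{equation}
For any nonrandom matrix $\B$ and vector $v$, expansion of the moments gives the standard bounds
\begin{equation}\label{eq:qf}
\Var(\xi^T\B\xi)\lesssim\|\B\|_2^2,\quad\E|\xi^T(\B-\diag\B)\xi|^4\lesssim\|\B\|_2^4,\quad\E|v^T\xi|^4\lesssim|v|^4 .
\end{equation}

We use two results on martingale differences $d_i$. The first is the Burkholder--Rosenthal inequality in Hilbert space~\cite[Theorem 4.1]{Pi}: for $p\ge2$,
\begin{equation}\label{eq:Ros}
\Big\|\max_k\Big|\sum_{i\le k}d_i\Big|\Big\|_{L^p}\lesssim\Big\|\sum_i\E_{i-1}|d_i|^2\Big\|_{L^{p/2}}^{1/2}+\big\|\max_i|d_i|\big\|_{L^p}.
\end{equation}
The second is the martingale central limit theorem~\cite[Corollary 3.1 and Theorem 2.23]{HH}. Suppose that a real array satisfies the conditional Lindeberg condition and $\sum_i\E_{i-1}d_i^2\to\sigma^2$ in probability, with $\sigma^2$ constant. Then $\sum_id_i$ converges to $\mathcal N(0,\sigma^2)$, while $\sum_id_i^2\to\sigma^2$ and $\max_i|d_i|\to0$ in probability.

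\begin{lemma}\label{l:ratio}
Let $D=1+\delta+Z$ and $D'=1+\delta'+Z'$, where $|\delta|,|\delta'|\le1/4$ are nonrandom and $Z,Z'$ are centered with variances $O(1/j)$. Let $0\le r\le C$, and let $u,v$ satisfy
$$
|\E u|\lesssim r,\quad\Var u\lesssim r^2/j,\quad|\E v|\lesssim1,\quad\Var v\lesssim1/j .
$$
Then
$$
\frac{uv}{DD'}\,\ind\{|Z|,|Z'|\le1/4\}=\frac{\E u\,\E v}{(1+\delta)(1+\delta')}+\chi'+\chi'',
$$
where $\E\chi'=0$ and $\E|\chi'|^2+\E|\chi''|\lesssim r/j$. The same holds with one of the denominators omitted on both sides.
\end{lemma}

\begin{proof}
Put $u^\circ=u-\E u$, $v^\circ=v-\E v$ and $z=|Z|+|Z'|$. Let $\chi'$ be the linear term in the Taylor expansion of the fraction in $u^\circ,v^\circ,Z,Z'$. Both on the event and on its complement, where $z>1/4$,
$$
|\chi''|\lesssim|u^\circ v^\circ|+(|u^\circ|+r|v^\circ|)z+rz^2 .
$$
It remains to apply the Cauchy--Schwarz inequality.
\end{proof}

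\begin{lemma}\label{l:rec}
Let $X_k$ be an adapted process in a Hilbert space with $X_0=0$, and let $\tau$ be a stopping time. Suppose that for $k\le\tau$
$$
X_k=\gamma_kX_{k-1}+\chi_k,\qquad\chi_k=\Rem(\rho_k),\qquad|\gamma_k|\le(1+e_k)a_{k-1}/a_k .
$$
Here the $\gamma_k$ are predictable scalars, $a_k>0$ is nonrandom and nondecreasing, and $e_k\ge0$ is nonrandom with $\sum e_k\le C$. Then for $p\ge2$
$$
\Big\|\max_{i\le k\wedge\tau}a_i|X_i|\Big\|_{L^p}\lesssim a_k+\sum_{i\le k}\frac{a_i}{j_i}\|\rho_i\ind\{i\le\tau\}\|_{L^p}.
$$
\end{lemma}

\begin{proof}
Write $\gamma_ka_k/a_{k-1}=(1+e_k)t_ku_k$ with predictable $t_k\in[0,1]$ and $|u_k|=1$. Put $P_k=\prod_{i\le k}(1+e_i)u_i$, so that $|P_k|\asymp1$. The process $\tilde X_k=a_kX_k/P_k$ satisfies $\tilde X_k=t_k\tilde X_{k-1}+a_k\chi_k/P_k$. Summation by parts gives
$$
|\tilde X_k|\le2\max_{l\le k}\Big|\sum_{i\le l}a_i\chi_i/P_i\Big|.
$$
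Stop this sum at $\tau$ and split it into its compensator and a martingale. Let $\Sigma$ be the sum in the statement. The compensator contributes $O(\Sigma)$. By~\eqref{eq:Ros} the martingale contributes $O(\sqrt{a_k\Sigma}+a_k)$.
\end{proof}

\end{document}
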